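\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[The Riemann hypothesis for Weng's zeta functions]{The Riemann hypothesis for Weng's\\ zeta functions of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M26. Secondary 14G10, 14H60, 30C15.}

\begin{abstract}
Weng's zeta function of rank $n$ counts sections of semistable vector bundles on a curve over a finite field. We prove Weng's conjecture that it satisfies the Riemann hypothesis, for every curve and every rank. Over number fields we prove the corresponding conjecture for all but finitely many pairs consisting of a field and a rank. In particular it holds over $\mathbb Q$ in every sufficiently large rank. We also give examples and state some open problems.
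\end{abstract}

\maketitle

\section{Introduction}

The sum of a Hermite-Biehler function and its reflection has only real zeros. P\'olya~\cite{Polya} used this principle on an approximation to the Riemann $\xi$-function, and Adams and Cardon~\cite{AC} extended it to long sums of shifts of an entire function. Behind such results lies the hope of proving a Riemann hypothesis for functions that come from arithmetic. In this paper we do so for Weng's non-abelian zeta functions, which are long sums of shifts of an ordinary zeta function.

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb F_q$. Its zeta function of rank $n$ is
\begin{equation}\label{eq:def}
\zeta_{X,n}(s)=\sum_V\frac{q^{h^0(X,V)}-1}{|\Aut V|}\,q^{-s\deg V},
\end{equation}
where $V$ runs over the isomorphism classes of semistable vector bundles of rank $n$ whose degree is divisible by $n$. For $n=1$ this is the usual zeta function $\zeta_X$. For every $n$ it is a rational function of $q^{-ns}$ with a numerator of degree $2g$, and Weng conjectured that its zeros lie on $\re s=\frac12$; see \cite{WengBook,WZ1}. For $n=1$ this is Weil's theorem, for $g=0$ there are no zeros, and Weng and Zagier~\cite{WZ1} proved the case $g=1$. Our main result settles all the remaining cases.

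\begin{theorem}\label{thm:curves}
Let $g\ge2$ and $n\ge2$. Then all zeros of $\zeta_{X,n}(s)$ are simple and lie on the line $\re s=\frac12$.
\end{theorem}

Weng made the same conjecture for the zeta function $\widehat\zeta_{K,n}$ of rank $n$ of a number field $K$, whose formula is recalled in \S\ref{sec:fields}. Here our result falls short of the full conjecture by a finite set, which we do not determine.

\begin{theorem}\label{thm:fields}
For all but finitely many pairs $(K,n)$ with $n\ge3$, all zeros of $\widehat\zeta_{K,n}(s)$ are simple and lie on the line $\re s=\frac12$.
\end{theorem}

Thus there is an absolute constant $n_0$ such that the conjecture holds for every $K$, including $\mathbb Q$, in every rank $n\ge n_0$. No hypothesis on the zeros of $\zeta_K$ is needed.

In \S\ref{sec:background} we review earlier work and the formula from which we start. Theorem~\ref{thm:curves} is proved in \S\ref{sec:proof} and Theorem~\ref{thm:fields} in \S\ref{sec:fields}. Examples and open problems are collected in \S\ref{sec:examples}.

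\section{A theorem of P\'olya and a formula of Weng and Zagier}\label{sec:background}

P\'olya's Hilfssatz II \cite{Polya} concerns a real entire function $G$ of genus $0$ or $1$ whose zeros are real and which has at least one zero. It asserts that $e^{ib}G(z+ia)+e^{-ib}G(z-ia)$ has only real zeros for $a>0$ and real $b$. Weng's functions of rank two are two-term sums of a similar kind. Their Riemann hypothesis is due to Lagarias and Suzuki~\cite{LS} over $\mathbb Q$ and to Yoshida for curves (see \cite{Weng3}).

Over $\mathbb Q$, Suzuki~\cite{Suzuki} treated rank $3$ and Ki~\cite{Ki} ranks $4$ and $5$. For each fixed rank, the work of Ki, Komori and Suzuki~\cite{KKS} places all but finitely many zeros on the line. For curves of genus at least two, the closest results known to us are Weng's work on rank $3$ \cite{Weng3} and Shi's result for genus two as $n\to\infty$ \cite{Shi}.

By Weil's theorem there are real numbers $\tau_1,\dots,\tau_g$ with $|\tau_i|\le2\sqrt q$ such that
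\[
\xi(w):=q^{(g-1)w}\zeta_X(w)=\frac{p(Y(w))}{Y(w)-q-1},\qquad
Y(w)=q^w+q^{1-w},\qquad p(Y)=\prod_{i=1}^g(Y-\tau_i).
\]
Put $\xi_1=p(q+1)/(q-1)$, $\xi_k=\xi(k)$ for $k\ge2$, and $v_k=\xi_1\cdots\xi_k$. Define
\begin{equation}\label{eq:L}
L_0(w)=1,\qquad L_m(w)=\sum_{k=1}^m\frac{v_kL_{m-k}(k)}{1-q^{w+k}}\quad(m\ge1).
\end{equation}
We use the variable $\sigma=ns$ and set
\[
Z_n(\sigma)=q^{(g-1)(\sigma-\binom n2)}\zeta_{X,n}(\sigma/n),\qquad
H_n(\sigma)=(q^\sigma-1)(1-q^{n-\sigma})Z_n(\sigma).
\]
The following formula rests on the wall-crossing computation of Mozgovoy and Reineke~\cite{MR}. In \cite{WZ2} the functions $L_m$ are written out as sums over the compositions of $m$.

\begin{proposition}[Weng-Zagier \cite{WZ2}]\label{prop:WZ}
For $n\ge1$,
\begin{equation}\label{eq:WZ}
Z_n(\sigma)=\sum_{\substack{a+b=n-1\\ a,b\ge0}}L_a(\sigma-a)\,\xi(\sigma-a)\,L_b(1+a-\sigma).
\end{equation}
\end{proposition}

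On the other hand, pairing $V$ with its Serre dual in \eqref{eq:def} and applying the Riemann-Roch theorem gives
\begin{equation}\label{eq:RR}
\begin{split}
Z_m(\sigma)&=U_m(\sigma)+\frac{\beta_m(q^m-1)}{(q^\sigma-1)(1-q^{m-\sigma})},\\
U_m(\sigma)&=\sum_{j=0}^{g-1}\alpha_{m,j}\bigl(q^{j\sigma}+q^{j(m-\sigma)}\bigr),
\end{split}
\end{equation}
with $\alpha_{m,j}\ge0$ and $\beta_m>0$. So $H_n$ is a Laurent polynomial in $q^\sigma$ with exponents between $-g$ and $g$, and it is real on $\re\sigma=n/2$.

The coefficients in \eqref{eq:WZ} have poles and do not have the product form required in \cite{AC}. As in \cite{Ki,KKS} we split the sum into conjugate halves, and we follow Gram's classical device of testing the sign where the leading term is real. Two further ideas make this work for all $q$, $g$ and $n$. A test point can come close to the poles only when the competing coefficients are small. At the central point, where the terms cancel heavily, a recursion in the rank determines the sign.

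\section{Proof of Theorem~\ref{thm:curves}}\label{sec:proof}

Throughout this section $g\ge2$. Put
\[
R_{k,l}=\frac{v_kv_l}{v_{k+l}},\qquad
\ell_m(w)=\frac{(1-q^{w+m})L_m(w)}{v_m},\qquad
e_{k,m}=R_{k,m-k}\,\ell_{m-k}(k).
\]
Then \eqref{eq:L} becomes
\begin{equation}\label{eq:ell}
\ell_m(w)=1-\sum_{k=1}^{m-1}e_{k,m}f_{k,m}(w),\qquad
f_{k,m}(w)=\frac{q^{w+m}-1}{(q^m-1)(q^{w+k}-1)}.
\end{equation}
Let $\sigma=n/2+i\theta/\log q$ with $0<\theta\le\pi$. The terms $(a,b)$ and $(b,a)$ of \eqref{eq:WZ} are complex conjugates. Hence
\begin{equation}\label{eq:EW}
H_n(\sigma)=2v_{n-1}\re\bigl(E(\sigma)W\bigr),\qquad E(\sigma)=\frac{p(Y(\sigma))}{1-q^{1-\sigma}},
\end{equation}
where
\[
W=\ell_{n-1}(1-\sigma)-\sideset{}{'}\sum_{1\le a\le(n-1)/2}R_{a,b}\,\ell_a(\sigma-a)\,\ell_b(1+a-\sigma)\frac{\xi(\sigma-a)}{E(\sigma)}.
\]
Here $b=n-1-a$, and the prime means that a term with $a=b$ is halved. We write
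\begin{gather*}
A=q^{n/2},\qquad c=\cos\theta,\qquad S=(A-q/A)\sin\theta,\qquad \gamma_m=Y(m)-q-1,\\
d(x)=|q^xe^{i\theta}-1|,\qquad \lambda=\max(1,1/d(0)),\qquad
\varphi_i=\arg(Y(\sigma)-\tau_i)\in[0,\pi].
\end{gather*}
The main step is the following proposition.

\begin{proposition}\label{prop:main}
If $n\ge3$ and $\varphi_1+\dots+\varphi_g\ge\pi$, then $\re W>0$.
\end{proposition}

Its proof uses three groups of estimates, which are established in Lemmas~\ref{lem:R}--\ref{lem:gain} below.

\smallskip\noindent\textbf{(A)} We have $R_{1,1}\le0.85$, $R_{1,2}\le1.12$, $R_{1,3}\le0.86$ and $R_{2,2}\le1.14$. Also $R_{k,l}\le0.53$ if $k+l\ge5$, and $R_{k,l}\le20.25\cdot2^{-k-l}$ if $k+l\ge6$. If $q\ge3$, then $R_{1,1}\le\frac34$, $R_{1,2}\le\frac12$ and $R_{1,3},R_{2,2}\le\frac14$. Finally, $R_{k,l}\le\kappa\,\xi_1/\xi_{k+l}$, where $\kappa=1.33$ if $k=l=2$, $\kappa=1.02$ if $\{k,l\}=\{2,3\}$, and $\kappa=1$ otherwise.

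\smallskip\noindent\textbf{(B)} We have $0\le e_{k,m}\le R_{k,m-k}$ and $e_{1,3},e_{2,4}\le0.51$. Also $|\ell_m(w)|\le1$ for $\re w\ge-\frac12$, and $0.29\le\ell_m(+\infty)\le1$.

\smallskip\noindent\textbf{(C)} Assume $\sum\varphi_i\ge\pi$ and $m\ge2$. If $n=3$ and $c\ge0.85$, or $n=4$ and $c\ge\frac23$, or $n\ge5$ and $c\ge\frac12$, then $g\ge3$ and
\begin{equation}\label{eq:gain}
\frac{\xi_1}{\xi_m}\le\frac{\gamma_m}{(q-1)\bigl(1+\pi\gamma_m/(2S)\bigr)^2}\le\frac S{2\pi(q-1)}.
\end{equation}
If $n\ge6$, then for every value of $c$,
\begin{equation}\label{eq:gain2}
\lambda\,\xi_1/\xi_m\le2.87\,q^{n/2-m}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
To each index $a$ attach $j=n/2-1-a\ge-\frac12$. By \eqref{eq:ell} and (B) we have $1-\re W\le\Delta:=\Delta_0+\sum'\Delta_a$, where
\begin{gather*}
\Delta_0=\sum_{k=1}^{n-2}\frac{e_{k,n-1}\re z_k}{q^{n-1}-1},\qquad
z_k=\frac{Ae^{i\theta}-1}{B_ke^{i\theta}-1},\qquad B_k=q^{k+1-n/2},\\
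\Delta_a=R_{a,b}\,|\ell_b(1+a-\sigma)|\,\rho_aG_a,\qquad
\rho_a=\left|\frac{p(Y(\sigma-a))}{p(Y(\sigma))}\right|,\qquad
G_a=\frac{q^{-a}d(n/2-1)}{d(j+1)\,d(j)}.
\end{gather*}
We must show that $\Delta<1$. By (B), $|\ell_b(1+a-\sigma)|\le1$ whenever $j\le\frac12$.

As $e^{i\theta}$ runs over the unit circle, $z_k$ runs over a circle or line that is symmetric about the real axis. Therefore
\begin{equation}\label{eq:rez}
\re z_k\le\frac{A-1}{B_k-1}\quad(B_k>1),\qquad
\re z_k\le\frac{A+1}{B_k+1}\quad(B_k\le1).
\end{equation}
For $|y|\le x$ the quotient $d(x)/d(y)$ is a nonincreasing function of $\theta$. This applies to $|z_k|$, and it also gives
\begin{equation}\label{eq:G}
G_1=\frac1{q\,d(n/2-2)},\qquad G_a\le\frac{q^j}{(q^{j+1}-1)\,d(j)}.
\end{equation}
Since $d(x)^2=(q^x-1)^2+q^xd(0)^2$, the quantity $d(x)$ increases with $q$ for $x\ge0$, while $d(x)/(q^m-1)$ decreases with $q$ for $0\le x\le m$. The bounds \eqref{eq:rez}, once divided by $q^{n-1}-1$, also decrease with $q$. We therefore evaluate these factors at the least admissible $q$, which is $2$ unless stated otherwise.

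If $\tau_i=2\sqrt q\cos\psi$ and $\eta=\frac{n-1}2\log q$, then
\[
|Y(\sigma)-\tau_i|^2=4q\,(\cosh\eta-\cos(\theta+\psi))(\cosh\eta-\cos(\theta-\psi)).
\]
Replacing $\sigma$ by $\sigma-a$ replaces $\eta$ by $\eta'=(j+\frac12)\log q\in[0,\eta)$. Hence
\[
\rho_a\le\left(\frac{1+\cosh\eta'}{1+\cosh\eta}\right)^g.
\]
This bound is largest for $q=g=2$, where it gives the following values.
\[
\begin{array}{c|ccccc}
n&3&4&5&6&\ge7\\\hline
\rho_1&0.8&0.633&0.52&0.44&0.39\\
\rho_a\ (a\ge2)&&&0.41&0.28&0.39
\end{array}
\]
Moreover, $\rho_a\le0.2$ if $n\ge7$ and $j\le\frac12$. If $n=5$ and $g\ge3$, then $\rho_1\le0.374$ and $\rho_2\le0.263$.

\smallskip\emph{Rank $3$.} Here
\[
\Delta\le R_{1,1}\left(\frac{\re z_1}{q^2-1}+\frac{0.4}{\sqrt q\,d(1/2)}\right).
\]
If $q\ge3$, then $\Delta\le\frac34(0.72+0.32)<1$. If $q=2$ and $c\le0.85$, then
\[
\re z_1=\frac{5-3\sqrt2\,c}{3-2\sqrt2\,c}\le2.34,\qquad d(1/2)\ge0.77,
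\]
so $\Delta\le0.85(0.78+0.37)<1$. If $q=2$ and $c>0.85$, then $S\le1.12$, and \eqref{eq:gain} gives $R_{1,1}\le0.18$. So $\Delta\le0.18(1.48+0.69)<1$.

\smallskip\emph{Rank $4$.} If $c\le\frac23$, then $d(0)\ge0.816$, and at $q=2$ we have $|z_2|\le\sqrt5$. Thus
\[
\Delta\le\frac{0.51\cdot2.5+1.12\sqrt5}7+\frac{1.12\cdot0.633}{2\cdot0.816}<0.98.
\]
If $c>\frac23$, then \eqref{eq:rez} gives $\Delta_0\le(0.51\cdot2.5+1.12\cdot3)/7<0.67$. Since $S\le(q^2-q^{-1})d(0)$, inequality \eqref{eq:gain} gives
\[
\Delta_1\le0.633\,(1+q^{-1}+q^{-2})/(2\pi)<0.18.
\]

\emph{Rank $5$.} Here $G_2=q^{-3/2}d(3/2)/d(1/2)^2$, which is nonincreasing in $\theta$. Suppose $c\le\frac23$. At $q=2$ we have $\re z_1\le3.9$, $|z_2|\le4.79$ and $|z_3|\le2.21$. Also $G_1\le0.48$. At $c=\frac23$ we have $d(3/2)\le q^{3/2}$, so $G_2\le0.9$. Therefore
\[
\Delta\le\frac{0.86(3.9+2.21)+0.51\cdot4.79}{15}+0.86\cdot0.52\cdot0.48+\frac{1.14\cdot0.41\cdot0.9}2<0.95.
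\]
Suppose $c>\frac23$, so that $g\ge3$. For $q=2$ we have $S\le3.953$ and $\gamma_4=13.125$, and \eqref{eq:gain} gives $R_{1,3}\le0.34$ and $R_{2,2}\le0.46$. By (A) these two bounds also hold for $q\ge3$. The values at $\theta=0$ give $G_1\le1.21$ and $G_2\le(1+q^{-1/2}+q^{-1})/(q-\sqrt q)\le3.77$. With \eqref{eq:rez} we obtain
\[
\Delta\le\frac{0.34(3.9+2.55)+0.46\cdot11.25}{15}+0.34\cdot0.374\cdot1.21+\frac{0.46\cdot0.263\cdot3.77}2<0.88.
\]

\emph{Rank $6$.} By \eqref{eq:rez}, $\Delta_0\le0.53(6+4.5+7+\frac73)/31<0.34$. By \eqref{eq:gain2}, $e_{1,4}/d(0)\le1.44$. So \eqref{eq:ell} gives
\[
|\ell_4(2-\sigma)|\le1+\bigl(1.44\cdot9+0.51\cdot7+0.86\cdot\tfrac73\bigr)/15<2.24.
\]
As $G_1\le\frac12$, we get $\Delta_1\le0.53\cdot2.24\cdot0.44/2<0.27$. As $G_2\le\lambda$, inequality \eqref{eq:gain2} gives $\Delta_2\le1.02\cdot2.87\cdot0.28/4<0.21$. Thus $\Delta<0.82$.

\smallskip\emph{Rank $n\ge7$.} Put $r=20.25\cdot2^{1-n}<0.317$. At most $n/2-1$ of the $B_k$ are at most $1$. For the others, $\sum(B_k-1)^{-1}\le\sum_{i\ge1}(2^{i-1/2}-1)^{-1}<3.4$. Hence
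\[
\Delta_0\le r\Bigl(\frac n2+2.4\Bigr)\frac{2^{n/2}+1}{2^{n-1}-1}<0.37.
\]
Let $j\ge1$, so that $b=n/2+j\ge5$. For real $y$,
\[
\lambda^2d(y)^2\ge q^{2y}-q^y+1\ge\tfrac34\max(1,q^{2y}).
\]
Also $(A+1)/(q^b-1)\le1.13\,q^{-j}$ and $\sum_{k\ge1}\min(1,q^{j-k})\le j+1$. Now \eqref{eq:ell} and \eqref{eq:gain2} give
\[
|\ell_b(1+a-\sigma)|\le1+1.02\cdot2.87\cdot1.13\cdot\tfrac2{\sqrt3}\,(j+1)4^{-j}<3.
\]
By \eqref{eq:G}, $G_a\le(2^j-1)^{-1}-(2^{j+1}-1)^{-1}$ for $j>0$, and these bounds telescope. Further, $G_a\le\lambda$ for $j=0$ and $G_a\le5.83$ for $j=-\frac12$. For odd $n$ we conclude that
\[
\sideset{}{'}\sum\Delta_a\le r\Bigl(\frac{3\cdot0.39}{2^{3/2}-1}+0.2\Bigl(1.87+\frac{5.83}2\Bigr)\Bigr)<0.51.
\]
For even $n$ we have $r<0.16$, and we use \eqref{eq:gain2} for the term $j=0$. This gives $\sum\Delta_a\le0.16\cdot3\cdot0.39+0.2\cdot2.87/8<0.26$. In both cases $\Delta<1$.
\end{proof}

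We now supply the three groups of estimates.

\begin{lemma}\label{lem:R}
The estimates \textup{(A)} hold.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:logder}
\frac{p'(Y)}{p(Y)}=\sum_{i=1}^g\frac1{Y-\tau_i}\ge\frac4{2Y+q+1}\qquad(Y\ge q+1).
\end{equation}
For $g\ge3$ the sum is at least $3/(Y+q+1)$, which suffices. For $g=2$ the curve is a double cover of $\mathbb P^1$, so $q+1-\tau_1-\tau_2=|X(\mathbb F_q)|\le2(q+1)$. The claim then follows from the inequality between the arithmetic and harmonic means.

Put $y_k=Y(k)/(q+1)$, $x_1=1$, and
\[
x_k=\frac{q-1}{9(q+1)}\cdot\frac{(2y_k+1)^2}{y_k-1}\ge\frac{4(q-1)q^k}{9(q+1)^2}\ge\frac{2^k}{20.25}\qquad(k\ge2).
\]
Integrating \eqref{eq:logder} gives $\xi_i/\xi_k\le x_i/x_k$ for $i\le k$. For $k\le l$ it follows that
\[
R_{k,l}=\frac{\xi_1}{\xi_{k+l}}\prod_{i=2}^k\frac{\xi_i}{\xi_{l+i-1}}
\le\frac{\xi_1}{\xi_{k+l}}\prod_{i=2}^k\frac{x_i}{x_{l+i-1}}
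\le\frac1{x_{k+l}}\prod_{i=2}^k\frac{x_i}{x_{l+i-1}}.
\]
The function $(2y+1)^2/(y-1)$ has minimum $24$ on $(1,\infty)$, attained at $y=\frac52$, and increases thereafter. For $q\ge3$ the sequence $x_k$ is therefore increasing, with $x_2\ge\frac43$, $x_3\ge2$ and $x_4\ge4.5$. For $q=2$,
\[
x_2=1.1851\ldots,\quad x_3=0.8941\ldots,\quad x_4=1.1687\ldots,\quad x_5=1.9140\ldots,
\]
and the sequence increases from $x_3$ on. So the last product exceeds $1$ only if $q=2$ and $(k,l)$ is $(2,2)$ or $(2,3)$. It is then $x_2/x_3<1.326$ or $x_2/x_4<1.015$. All of (A) follows.
\end{proof}

\begin{lemma}\label{lem:ell}
The estimates \textup{(B)} hold.
\end{lemma}

\begin{proof}
We show by induction on $m$ that $0\le\ell_m(w)\le1$ for real $w\ge1$. We have $\ell_1=1$, and the induction hypothesis gives $0\le e_{k,m}\le R_{k,m-k}$.

For $q\ge3$ the bounds on $e_{1,3}$ and $e_{2,4}$ follow from (A). For $q=2$ we have $\ell_2(k)\le1-\frac23R_{1,1}$. Moreover, $R_{1,2}=R_{1,1}\xi_2/\xi_3$ and $R_{2,2}=R_{1,1}\xi_2^2/(\xi_3\xi_4)$ are both at most $1.35R_{1,1}$. Hence
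\[
e_{1,3},\,e_{2,4}\le1.35R_{1,1}\bigl(1-\tfrac23R_{1,1}\bigr)\le1.35\cdot\tfrac38<0.51.
\]

For real $w>-1$ the function
\[
f_{k,m}(w)=\frac{q^{-k}}{1-q^{-m}}\cdot\frac{1-q^{-w-m}}{1-q^{-w-k}}
\]
is positive and decreases in both $w$ and $q$. Taking $q=2$ in \eqref{eq:ell} gives these upper bounds for $1-\ell_m(w)$.
\[
\begin{array}{c|cccc}
&m=2&m=3&m=4&m\ge5\\\hline
w=-\frac12&1.26&1.23&1.75&1.28\\
w=1&0.67&0.71&0.87&0.66\\
w=+\infty&0.57&0.62&0.71&0.53
\end{array}
\]
The second row completes the induction, and the third bounds $\ell_m(+\infty)$.

Finally, let $x=\re w\ge-\frac12$. The argument used for \eqref{eq:rez} shows that $\re(1/f_{k,m}(w))\ge1/f_{k,m}(x)$. Thus $f_{k,m}(w)$ lies in the closed disc with diameter $[0,f_{k,m}(x)]$. By the first row, $1-\ell_m(w)$ lies in the disc with diameter $[0,2]$, which means that $|\ell_m(w)|\le1$.
\end{proof}

\begin{lemma}\label{lem:gain}
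The estimates \textup{(C)} hold.
\end{lemma}

\begin{proof}
The quotient $(q+1)/(A+q/A)$ decreases in $q$ and $n$. For $q=2$ and $n=3,4,5$ it is at most $0.85$, $\frac23$, $\frac12$, respectively. So the conditions on $c$ give $\re Y(\sigma)\ge q+1$. It follows that $\varphi_i<\pi/2$, whence $g\ge3$, and that $\varphi_i\le\tan\varphi_i\le S/(q+1-\tau_i)$. By Bernoulli's inequality,
\[
\frac{p(Y(m))}{p(q+1)}=\prod_i\Bigl(1+\frac{\gamma_m}{q+1-\tau_i}\Bigr)
\ge\prod_i\Bigl(1+\frac{\pi\gamma_m}{2S}\Bigr)^{2\varphi_i/\pi}
\ge\Bigl(1+\frac{\pi\gamma_m}{2S}\Bigr)^2.
\]
The left side equals $\gamma_m\xi_m/((q-1)\xi_1)$, so \eqref{eq:gain} follows.

Let $n\ge6$. If $c\le\frac12$, then $\lambda=1$. In this case \eqref{eq:gain2} follows from $\xi_1/\xi_m\le1/x_m$, because $9(q+1)^2/(4(q-1))\le2.87q^3$. If $c>\frac12$, then $S\le A/\lambda$. By \eqref{eq:logder}, $p(Y(m))/p(q+1)\ge(2y_m/3)^2$. Taking the geometric mean of our two lower bounds, we find that $\xi_m/\xi_1\ge\pi(q-1)y_m/(3S)$. Hence $\lambda\xi_1/\xi_m\le(9/\pi)q^{n/2-m}$.
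\end{proof}

Proposition~\ref{prop:main} says nothing about $\theta=0$, where individual terms of \eqref{eq:WZ} may be infinite. We treat this point by a recursion in the rank.

\begin{proposition}\label{prop:centre}
For $n\ge2$ we have $H_n(n/2)>0$.
\end{proposition}

\begin{proof}
Put $c_k=(q^k-1)v_k\ell_k(+\infty)>0$. We first show that
\[
F_m(w):=(q^m-1)(1-q^{w+m})L_m(w)-\sum_{k=1}^mc_kL_{m-k}(w)
\]
vanishes identically. It is a rational function of $q^w$ that tends to $0$ at infinity, and its only possible poles are simple poles at $q^w=q^{-j}$ with $1\le j<m$. By \eqref{eq:L}, its principal part at such a point is $v_jF_{m-j}(j)/(1-q^{w+j})$. Induction on $m$ gives $F_m=0$.

Multiply the term $(a,b)$ of \eqref{eq:WZ} by
\[
q^{n-1}-1=(q^a-1)+(q^b-1)+(q^a-1)(q^b-1)
\]
and use $F_a(\sigma-a)=F_b(1+a-\sigma)=0$. After summing we obtain
\begin{equation}\label{eq:rec}
\begin{split}
(q^{n-1}-1)H_n(\sigma)={}&\sum_{k=1}^{n-1}c_k\bigl[(q^\sigma-1)Z_{n-k}(\sigma)+(q^{n-\sigma}-1)Z_{n-k}(\sigma-k)\bigr]\\
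&-\sum_{\substack{k,l\ge1\\k+l<n}}c_kc_lZ_{n-k-l}(\sigma-k).
\end{split}
\end{equation}
Insert \eqref{eq:RR} on the right. The total contribution of the terms containing the $\beta_m$ is a Laurent polynomial in $q^\sigma$, since everything else in \eqref{eq:rec} is one. It is bounded as $q^\sigma$ tends to $0$ or $\infty$. It is therefore equal to its limit at $\infty$, which is $\sum_kc_k\beta_{n-k}(q^{n-k}-1)>0$.

On the real axis $U_m$ is nonnegative, convex, and symmetric about $m/2$. Hence $U_{n-N}(n/2-k)\le U_{n-N}(n/2)$ for $0\le k\le N$, with equality for $k=N$. This gives
\[
(q^{n-1}-1)H_n(n/2)>\sum_{N=1}^{n-1}U_{n-N}(n/2)\Bigl[2(q^{n/2}-1)c_N-\sum_{k+l=N}c_kc_l\Bigr].
\]
By (B),
\begin{align*}
2(q^{n/2}-1)c_N&\ge0.58\sqrt q\,(q^{N/2}+1)(q^{N/2}-1)^2v_N,\\
\sum_{k+l=N}c_kc_l&\le(q^{N/2}-1)^2v_N\sum_{k+l=N}R_{k,l}.
\end{align*}
By (A), the last sum is at most $0.85$ for $N=2$ and at most $2.86$ for $N\ge3$. The factor $0.58\sqrt q\,(q^{N/2}+1)$ exceeds $2.4$ and $3.1$ in these two cases. So every bracket is positive.
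\end{proof}

It remains to count zeros. Let
\[
\Theta(\theta)=\arg E(\sigma)=\varphi_1+\dots+\varphi_g-\arg(1-q^{1-n/2}e^{-i\theta}),
\]
where the last argument lies in $[0,\pi/2)$. The function $\Theta$ is continuous on $(0,\pi]$, with $\Theta(0+)\le0$ and $\Theta(\pi)=g\pi$. For $1\le k\le g$, let $\theta_k$ be the least solution of $\Theta(\theta)=k\pi$. Then $0<\theta_1<\dots<\theta_g\le\pi$, and $\sum\varphi_i\ge\pi$ at each $\theta_k$.

By \eqref{eq:EW} and Proposition~\ref{prop:main}, $H_n$ has sign $(-1)^k$ at $\theta_k$. This is also true for $n=2$, where $W=1$. By Proposition~\ref{prop:centre}, $H_n$ is positive at $\theta_0=0$. Thus $H_n$ vanishes in each of the $g$ intervals $(\theta_{k-1},\theta_k)$, and also at the conjugate points. This gives $2g$ distinct zeros on the circle $|q^\sigma|=q^{n/2}$. By \eqref{eq:RR}, $H_n$ has at most $2g$ zeros as a function of $q^\sigma\in\mathbb C^*$, counted with multiplicity. Theorem~\ref{thm:curves} follows.

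\section{Proof of Theorem~\ref{thm:fields}}\label{sec:fields}

Let $K$ have degree $\nu$ and absolute discriminant $D$. In this section $\xi$ is the completed Dedekind zeta function of $K$, $\xi_1$ is its residue at $1$, and $P(w)=w(w-1)\xi(w)$. Define $\xi_k$, $v_k$ and $R_{k,l}$ as before, and put
\[
L_0=1,\qquad L_m(w)=-\sum_{k=1}^m\frac{v_kL_{m-k}(k)}{w+k}.
\]
With these meanings, let $Z_n$ be the sum \eqref{eq:WZ}. Up to a constant factor, $Z_n(ns)$ is Weng's function $\widehat\zeta_{K,n}(s)$ in its $SL_n$ form \cite{WengBook}, and we take this as the definition.

The function $H_n(\sigma)=\sigma(\sigma-n)Z_n(\sigma)$ is real and invariant under $\sigma\mapsto n-\sigma$. It is entire. Indeed, at an integer $0<j<n$ all poles of the terms are simple, and the residues of the terms with $a\ge j$ and with $a<j$ add up, respectively, to plus and minus
\[
\sum_{k=1}^j\sum_{l=1}^{n-j}\frac{v_kv_lL_{j-k}(k)L_{n-j-l}(l)}{k+l-1}.
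\]

Let $n\ge3$. Implied constants are absolute unless indicated otherwise. For real $x\ge2$,
\[
\frac{P'}P(x)=\frac12\log D+\frac\nu2\log x+O(\nu),
\]
which exceeds $\frac12\log D+4$ once $x\ge k_0$, an absolute constant. By the Hadamard product, $\re P'/P$ is a positive harmonic function on $\re w>1$. Harnack's inequality therefore gives an absolute $\epsilon>0$ such that $P(k+1)/P(k)\ge D^\epsilon$ for all $k\ge1$. After decreasing $\epsilon$ if necessary, we have $\xi_{k+1}/\xi_k\ge D^\epsilon/3$ for all $k$, and $\xi_{k+1}/\xi_k\ge e^2D^\epsilon$ for $k\ge k_0$.

Now $R_{k,l}$ is a product of $kl$ quotients $\xi_i/\xi_{i+1}$, of which at most $k_0^2$ have $i<k_0$. Hence
\begin{equation}\label{eq:Rnf}
R_{k,l}\ll D^{-\epsilon}e^{-k-l}.
\end{equation}
The functions $\ell_m(w)=-(w+m)L_m(w)/v_m$ satisfy
\[
\ell_m(w)=1-\sum_{k=1}^{m-1}R_{k,m-k}\,\ell_{m-k}(k)\frac{w+m}{m(w+k)}.
\]
Since $\sum me^{-m}$ converges, induction and \eqref{eq:Rnf} show that $\ell_m(k)\ll1$ for $k,m\ge1$. Let $\delta$ be the smaller of $1$ and the distance from $\sigma$ to $\{0,\dots,n\}$. At the arguments $w$ that occur in \eqref{eq:WZ}, we then have $\ell_m(w)=1+O(D^{-\epsilon}me^{-m}/\delta)$.

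Put $E(\sigma)=P(\sigma)/(\sigma-1)$. Then
\begin{multline*}
H_n(\sigma)/v_{n-1}=E(\sigma)\ell_{n-1}(1-\sigma)+E(n-\sigma)\ell_{n-1}(\sigma-n+1)\\
-\sum_{a=1}^{n-2}R_{a,b}\,\ell_a(\sigma-a)\,\ell_b(1+a-\sigma)\,\xi(\sigma-a).
\end{multline*}
The zeros of $P$ have real part at most $1$, so its Hadamard product gives
\begin{equation}\label{eq:shift}
|P(x'\pm it)|\le|P(x+it)|\qquad(x'\le x,\ x+x'\ge2).
\end{equation}
Consequently, for $\re\sigma\ge n/2$,
\begin{equation}\label{eq:approx}
\frac{H_n(\sigma)}{v_{n-1}E(\sigma)}=1+\frac{E(n-\sigma)}{E(\sigma)}+O\bigl(D^{-\epsilon}n^2e^{-n}\delta^{-4}\bigr).
\end{equation}

Let $\Theta(t)=\arg E(n/2+it)$, with $\Theta(0)=0$. By Stirling's formula, $\Theta(t)\to\infty$. Let $t_0$ be the least positive solution of $\Theta=\pi/4$, and for $k\ge1$ let $t_k$ be the least positive solution of $\Theta=k\pi$. Minkowski's bound $\nu\ll\log2D$ gives $\Theta'(t)\ll n\log2D$ for $0\le t\le1$. Hence $1/\delta\ll n\log2D$ at all the points $n/2+it_k$.

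If $n+D$ exceeds an absolute constant, the error in \eqref{eq:approx} is therefore less than $\frac14$ at these points, and also wherever $\delta=1$. By Hermite's theorem this excludes only finitely many pairs $(K,n)$. Fix any other pair. Then $H_n(n/2+it_k)$ has sign $(-1)^k$ for $k\ge0$. So $H_n$ has at least $2J$ distinct zeros on the line with $|t|<T:=t_J$.

We show that there are no others. Take $J$ and $M$ large, and consider the path
\[
n/2+M\ \longrightarrow\ n/2+M+iT\ \longrightarrow\ n/2+iT.
\]
Write $x=\re\sigma-n/2$. Where $x\ge\frac14$, inequality \eqref{eq:shift} and Stirling's formula give $|P(n-\sigma)|\le|P(\sigma-\frac14)|=o(|P(\sigma)|)$, uniformly as $T,M\to\infty$. In the strip $|x|\le\frac14$ at height $T$ we have $E'/E=\frac\nu2\log T+O_{K,n}(1)$. Since $E(n/2+iT)$ is real, it follows that
\[
E(n-\sigma)/E(\sigma)=\exp\bigl(-\nu x\log T+O_{K,n}(x)\bigr)\qquad(0\le x\le\tfrac14).
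\]
Thus $\re\bigl(E(n-\sigma)/E(\sigma)\bigr)\ge-\frac14$ along the whole path. By \eqref{eq:approx}, $\re(H_n/E)>0$ there, and $H_n/E$ is real at both ends.

As $E$ has no zeros or poles in $\re\sigma>1$, the argument of $H_n$ increases along the path by $\Theta(T)=J\pi$. By symmetry, the rectangle $|x|<M$, $|t|<T$ contains exactly $2J$ zeros, counted with multiplicity. These are the zeros already found, which proves Theorem~\ref{thm:fields}.

\section{Applications, examples, and questions}\label{sec:examples}

\begin{example}[Counting sections]
Write $\zeta_{X,n}(s)=\sum_{m\ge0}b_mT^m$ with $T=q^{-ns}$, and define $N_k$ by
\[
\sum_{m\ge0}b_mT^m=b_0\exp\Bigl(\sum_{k\ge1}N_kT^k/k\Bigr).
\]
Theorem~\ref{thm:curves} gives $|N_k-q^{nk}-1|\le2g\,q^{nk/2}$ for every $k$. In particular, the ratio $b_1/b_0$ of the weighted numbers of nonzero sections in degrees $n$ and $0$ obeys the Hasse-Weil bound for a curve of genus $g$ over $\mathbb F_{q^n}$. Bounds of this kind were derived from the conjecture in \cite{Weng3}.
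\end{example}

\begin{example}[A curve with many points]
The curve $y^2+y=(x^2+x)/(x^3+x+1)$ over $\mathbb F_2$ has genus two and six rational points, and $p(Y)=Y^2+3Y+1$. With $u=2^\sigma+2^{n-\sigma}$, the recursion \eqref{eq:rec} gives
\[
H_2=\tfrac{19}2(2u^2+9u+6),\qquad H_3=\tfrac{19}{24}(404u^2+2337u+1400).
\]
The roots of $H_2$ are near $-0.81$ and $-3.69$, inside $(-4,4)$. Those of $H_3$ are near $-0.68$ and $-5.11$, inside $(-4\sqrt2,4\sqrt2)$.
\end{example}

Three questions remain.

\begin{problem}
Show that the exceptional set in Theorem~\ref{thm:fields} is empty. Over $\mathbb Q$ the undecided ranks are $6\le n<n_0$.
\end{problem}

\begin{problem}
Extend Theorem~\ref{thm:curves} to Weng's zeta functions of arbitrary pairs consisting of a reductive group and a maximal parabolic subgroup.
\end{problem}

\begin{problem}
Find a cohomological or spectral interpretation of the zeros of $\zeta_{X,n}$ that explains their position without estimates.
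\end{problem}

\end{document}
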